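\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}

\begin{document}
\title[Global convexity of renormalized volume]{\textbf{Global convexity of renormalized volume in the length spectrum}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized volume of geometrically finite hyperbolic 3-manifolds with incompressible boundary, rank-1 cusps allowed, is a convex function of the marked length spectrum. This follows from a sharp inequality that bounds the difference between the volumes of any two structures by the logarithm of the stretch of a random boundary geodesic. As a consequence, the skinning map decreases renormalized volume, and so does replacing the conformal boundary by a pleated surface. We also obtain a sharp bound for quasi-Fuchsian manifolds in terms of Bonahon's intersection number.
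\end{abstract}
\maketitle

\section{Introduction}

The renormalized volume $V_R$ assigns a finite volume to a geometrically finite hyperbolic 3-manifold $M$, and so defines a function on the Teichm\"uller space of $\partial M$ (see \cite{KS}, and \cite{GMR} for rank-1 cusps). For acylindrical $M$, Vargas Pallete \cite{VP} and, in the convex co-compact case, Moroianu \cite{Mor} showed that this function is convex near its critical point. Here we prove a convexity theorem on the whole deformation space. For any two conformal classes $b,c$ on an incompressible boundary,
\begin{equation}\label{eq:main}
V_R(b)-V_R(c)\ \leq\ \frac{3\pi}{2}\,|\chi(\partial M)|\,\log J(b,c).
\end{equation}
The number $J(b,c)$ is the factor by which the length of a random geodesic of the hyperbolic surface $b$ is multiplied when the geodesic is realized in the 3-manifold $M_c$ with conformal boundary $c$. It is linear in the marked length spectrum of $M_c$, and both sides of (\ref{eq:main}) vanish at $b=c$. So $V_R$ is a maximum of convex functions of the length spectrum.

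Sections \ref{sec:review} and \ref{sec:stretch} recall the variation of $V_R$ and define $J$. In Sections \ref{sec:dirichlet} and \ref{sec:dettrace} we attach a positive operator to the pair $(b,c)$, and show that the difference of volumes is given by its determinant and the stretch by its trace. Section \ref{sec:convexity} proves (\ref{eq:main}), its equality case and the convexity theorem. Section \ref{sec:skinning} shows that $V_R$ decreases under the skinning map and under passing to pleated surfaces. Finally, Section \ref{sec:remarks} bounds the volume of a quasi-Fuchsian manifold by an intersection number, and shows that $V_R$ is not convex for the Weil--Petersson metric, which answers a question in \cite{Sch19}.

Bridgeman, Brock and Bromberg \cite{BBB19} and Vargas Pallete \cite{VP2} proved that the critical point is the global minimum, and the gradient flow is known to converge to it \cite{BBVP}. Arbitrary pairs of points have been compared through their Weil--Petersson or Teichm\"uller distance \cite{Sch13,KM,BBB23}. Inequality (\ref{eq:main}) differs from these estimates in that it is exact to first order at every point, and it can decide which of two volumes is larger. Our determinant formula is an equivariant version of a classical idea. Schiffer \cite{Schiffer} found that the Fredholm determinant of a plane domain varies by a Schwarzian derivative. Takhtajan and Teo \cite{TT06} identified this determinant with the universal Liouville action, which is a renormalized volume by \cite{BBVPW}. See also \cite{Luo} for multiply connected domains and \cite{LS} for hyperbolic volume as an $L^2$-torsion. The main new step is to compute the trace of the same operator and find that it is a length.

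\section{Review of renormalized volume}\label{sec:review}

Throughout, $M=\mathbb{H}^3/\Gamma$ is an oriented geometrically finite hyperbolic 3-manifold with nonempty domain of discontinuity $\Omega$. Cusps are allowed. We write $\partial M=\Omega/\Gamma=S_1\cup\dots\cup S_n$. We assume that $M$ has \emph{incompressible boundary}, by which we mean that the stabilizer $\Gamma_U$ of every component $U$ of $\Omega$ is quasi-Fuchsian (so there are no compressing disks and no accidental parabolics). Then $U$ is a Jordan domain, and we denote its exterior by $U^*$. We call $M$ an \emph{interval bundle} if $\Omega$ has exactly two components.

The quasiconformal deformations of $M$ are parametrized by $\T=\T(\partial M)$. For $c=(c_1,\dots,c_n)\in\T$ we write $M_c$, $\Gamma_c$, $\Omega_c$ and $V_R(c)$. The limit set of $\Gamma_c$ has zero area \cite{Ahl}. For a closed curve $\gamma$ in $\partial M$, let $\ell_c(\gamma)$ be its translation length in $M_c$, and let $|\gamma|_c$ be its length on the hyperbolic surface $c$.

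If $U$ covers $S_k$, then $U^*/\Gamma_U$ is a marked conformal structure $\sigma_k(c)$ on $S_k$. We forget its orientation, so that Thurston's \emph{skinning map} $\sigma=(\sigma_1,\dots,\sigma_n)$ maps $\T$ to itself. Its fixed points are the \emph{geodesic classes}, those for which all components of $\Omega_c$ are round disks. For an interval bundle $\sigma$ is an involution.

The only property of $V_R$ that we use is its first variation. On a component $U$ of $\Omega_c$ take a Riemann map $\psi:U\to\DD$ and let $\phi_c=-S\psi$, where $S$ is the Schwarzian derivative. This quadratic differential pulls back to $S(\psi^{-1})$ on the unit disk $\DD$, and it descends to $\partial M$. For a Beltrami differential $\mu$,
\begin{equation}\label{eq:variation}
DV_R(\mu)=\re\int_{\partial M}\phi_c\,\mu\;dx\,dy .
\end{equation}
This is due to \cite{TT03,KS}, and it is stated in this form in \cite[Theorem 1.1]{BBB23}. For rank-1 cusps see \cite[Theorem 2]{GMR} and \cite[Section 6]{VP}. The usual normalizations of $V_R$ differ by an additive constant, and we take the one that vanishes on Fuchsian manifolds. We abbreviate
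\[
\kappa=\frac{3\pi}{2}\,|\chi(\partial M)| .
\]

\section{The stretch of a random geodesic}\label{sec:stretch}

The length of a random geodesic was introduced by Thurston (see \cite{Wol86,Bon}). We set it up in a form that allows cusps. A sequence of closed geodesics on a hyperbolic surface of finite area \emph{equidistributes} if the invariant probability measures that they carry in the unit tangent bundle converge weakly to the normalized Liouville measure. Such sequences exist by ergodicity of the geodesic flow and the closing lemma.

Fix $b,c\in\T$ and a component $U$ of $\Omega_c$ covering $S_k$, and write $b_k=\DD/G$. The markings give an isomorphism $G\to\Gamma_U$, which is induced by a quasiconformal homeomorphism of the sphere. Its restriction
\[
h=h_{b,U}:\partial\DD\to\partial U
\]
is determined by the isomorphism, and both $h$ and $h^{-1}$ are H\"older. A quasiconformal conjugacy extends to an equivariant bi-Lipschitz homeomorphism of $\mathbb{H}^3$ (\cite[Appendix B]{McM96}). Hence $h$ is the boundary map of an equivariant bi-Lipschitz embedding $F:\DD\to\mathbb{H}^3$ of the hyperbolic plane.

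Let $(x|y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$ be the Gromov product, extended continuously to ideal points $x,y$. By the stability of quasi-geodesics there is a constant $C$ such that
\begin{equation}\label{eq:gromov}
0\leq (Fx|Fy)_{Fz}\leq C\,(x|y)_z+C\qquad\text{for all }z\in\DD,\ x,y\in\overline{\DD}.
\end{equation}

\begin{lem}\label{lem:stretch}
If $\gamma_j$ equidistributes on $b_k$, then the limit
\[
J_k(b,c)=\lim_{j\to\infty}\frac{\ell_c(\gamma_j)}{|\gamma_j|_b}
\]
exists, is positive and does not depend on the sequence. Moreover, the geodesic ray $r_v$ in $\DD$ with initial vector $v$ satisfies $\frac1T d(Fr_v(0),Fr_v(T))\to J_k(b,c)$ for almost every unit vector $v$.
\end{lem}

\begin{proof}
The function $a_T(v)=d(Fr_v(0),Fr_v(T))$ descends to a continuous function on the unit tangent bundle of $b_k$, and $a_T/T$ lies between two positive constants. If $g_t$ is the geodesic flow, (\ref{eq:gromov}) gives $0\leq a_S+a_T\circ g_S-a_{S+T}\leq 2C$. So for every invariant probability measure $m$ the limit $\lambda(m)=\lim\frac1T\int a_T\,dm$ exists, and it differs from $\frac1T\int a_T\,dm$ by at most $2C/T$. Therefore $\lambda$ is continuous under weak convergence. Its value on the measure carried by a closed geodesic $\gamma$ is $\ell_c(\gamma)/|\gamma|_b$, so $J_k(b,c)$ is its value on the Liouville measure. The last statement is the subadditive ergodic theorem.
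\end{proof}

\begin{defi}
The stretch of $b$ in $M_c$ is
\[
J(b,c)=\sum_{k=1}^n\frac{\chi(S_k)}{\chi(\partial M)}\,J_k(b,c).
\]
\end{defi}

When $\partial M$ is closed, this is the length in $M_c$ of the Liouville current of $b$, divided by the length of the same current on the surface $b$.

\section{Dirichlet energy and traces}\label{sec:dirichlet}

Let $\D$ be the Hilbert space of real $W^{1,2}$ functions on the Riemann sphere modulo constants, with norm $\|u\|^2=\int|\nabla u|^2\,dx\,dy$. M\"obius transformations act on it by isometries. For an open set $U$ let $\D_0(U)$ be the closure of $C_c^\infty(U)$ in $\D$.

For a Jordan domain $U$ and $u\in\D$, project $u$ to $\D_0(U)^\perp$ and let $u^U$ be the restriction of the result to $U$. It is a harmonic function, defined up to a constant. If $u$ is continuous, then $u^U$ is the harmonic extension of $u|_{\partial U}$, by the Dirichlet principle. The next lemma is a form of the classical formulas for the Bergman and Schiffer kernels.

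\begin{lem}\label{lem:kernel}
Let $U$ be a Jordan domain with Riemann map $\psi:U\to\DD$ and hyperbolic metric $\rho|dz|^2$. For any orthonormal basis $(u_j)$ of $\D$,
\[
\sum_j|\nabla u_j^U|^2=\frac{\rho}{4\pi},\qquad\qquad\sum_j(\partial_z u_j^U)^2=\frac{S\psi}{24\pi}.
\]
\end{lem}

\begin{proof}
By M\"obius invariance we may assume that $U$ is bounded. Take $\varphi\in C_c^\infty(U)$ with integral zero. The functional $u\mapsto\int\varphi u$ is represented in $\D$ by the logarithmic potential $N\varphi$ of $\varphi$, normalized by $-\Delta N\varphi=\varphi$. The projection of $N\varphi$ to $\D_0(U)$ is the Green potential $N_U\varphi$. Hence $u\mapsto\int\varphi u^U$ is represented by $N\varphi-N_U\varphi$. For two such functions $\varphi_1,\varphi_2$, Parseval's identity gives
\[
\sum_j\int\varphi_1u_j^U\int\varphi_2u_j^U=\langle N\varphi_1-N_U\varphi_1,N\varphi_2\rangle=\iint q(z,\zeta)\varphi_1(z)\varphi_2(\zeta),
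\]
where $q$ is the difference of the two Green kernels:
\[
2\pi q(z,\zeta)=\log\left|\frac{\psi(z)-\psi(\zeta)}{z-\zeta}\right|-\log\big|1-\psi(z)\overline{\psi(\zeta)}\big| .
\]
The kernel $q$ is harmonic in each variable. Let $\varphi_1,\varphi_2$ be first derivatives of a radial bump function centered at $z$. The mean value property then gives
\[
\sum_j|\partial_zu_j^U|^2=\partial_z\partial_{\bar\zeta}\,q\big|_{\zeta=z}=\frac{1}{4\pi}\frac{|\psi'|^2}{(1-|\psi|^2)^2},\qquad
\sum_j(\partial_zu_j^U)^2=\partial_z\partial_{\zeta}\,q\big|_{\zeta=z}=\frac1{4\pi}\cdot\frac{S\psi}{6}.
\]
Since $|\nabla u|^2=4|\partial_z u|^2$ and $\rho=4|\psi'|^2(1-|\psi|^2)^{-2}$, the lemma follows.
\end{proof}

For $c\in\T$ let
\[
L_c=\D_0(\Omega_c)^\perp\cong\D/\D_0(\Omega_c),
\]
the space of functions in $\D$ that are harmonic on $\Omega_c$. Let $P_c$ be the orthogonal projection onto $L_c$. Since $\D_0(\Omega_c)$ is the orthogonal sum of the spaces $\D_0(U)$ over the components $U$, the function $P_cu$ restricts to $u^U$ on each component. In particular, for a component $U$ the sums in Lemma \ref{lem:kernel} may be taken over an orthonormal basis of $L_c$.

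The group $\Gamma\cong\Gamma_c$ acts on $L_c$. Choose a measurable fundamental domain $\F_c$ for its action on $\Omega_c$, and define a positive operator $K_c$ on $L_c$ by $\langle K_cu,u\rangle=\int_{\F_c}|\nabla u|^2$. By Lemma \ref{lem:kernel} and Gauss--Bonnet, $K_c$ has finite trace $\frac12|\chi(\partial M)|$. Because the limit set has zero area,
\begin{equation}\label{eq:partition}
\sum_{\gamma\in\Gamma}\gamma^{-1}K_c\gamma=1
\end{equation}
in the strong operator topology. For a bounded $\Gamma$-equivariant operator $T$ on $L_c$ put
\begin{equation}\label{eq:tau}
\tau_c(T)=\Tr(K_cT),\qquad\text{so that}\qquad\tau_c(1)=\tfrac12|\chi(\partial M)|.
\end{equation}
This is Atiyah's $\Gamma$-trace \cite{Ati}. We recall the properties that we need.

\begin{lem}\label{lem:trace}
\begin{enumerate}
\item If $T\geq0$ is equivariant, then $\tau_c(T)\geq0$, with equality only for $T=0$.
\item If $T:L_c\to L_b$ and $T':L_b\to L_c$ are bounded and equivariant, then $\tau_c(T'T)=\tau_b(TT')$.
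\item Let $\mu$ be a bounded $\Gamma_c$-invariant Beltrami differential, and let $T_\mu$ be the symmetric operator on $L_c$ with $\langle T_\mu u,u\rangle=-8\re\int\mu\,(\partial_zu)^2\,dx\,dy$. Then $3\pi\,\tau_c(T_\mu)=DV_R(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The number $\tau_c(T)$ is the squared Hilbert--Schmidt norm of $K_c^{1/2}T^{1/2}$. If it is zero, then $\gamma^{-1}K_c\gamma\,T=0$ for all $\gamma$, and $T=0$ by (\ref{eq:partition}).

(2) Using (\ref{eq:partition}) for $b$, then equivariance, and then (\ref{eq:partition}) for $c$,
\[
\tau_c(T'T)=\sum_\gamma\Tr(K_cT'\gamma^{-1}K_b\gamma T)=\sum_\gamma\Tr(K_bT\gamma K_c\gamma^{-1}T')=\tau_b(TT').
\]

(3) Define $K_\mu$ in the same way as $T_\mu$, but integrating only over $\F_c$. It is of trace class and $T_\mu=\sum_\gamma\gamma^{-1}K_\mu\gamma$. Hence $\tau_c(T_\mu)=\sum_\gamma\Tr(\gamma K_c\gamma^{-1}K_\mu)=\Tr K_\mu$. By Lemma \ref{lem:kernel},
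\[
\Tr K_\mu=-8\re\int_{\F_c}\mu\,\frac{S\psi}{24\pi}\,dx\,dy=\frac1{3\pi}\re\int_{\partial M}\phi_c\,\mu\,dx\,dy,
\]
and we conclude by (\ref{eq:variation}).
\end{proof}

\section{Volume as a determinant and length as a trace}\label{sec:dettrace}

Let $b,c\in\T$. Choose a $\Gamma_c$-invariant Beltrami coefficient $\mu$ that deforms $c$ to $b$, and let $w$ be a quasiconformal homeomorphism of the sphere with coefficient $\mu$, so that $w\Gamma_cw^{-1}=\Gamma_b$. The map $C_wu=u\circ w^{-1}$ is a bounded isomorphism of $\D$ that takes $\D_0(\Omega_c)$ to $\D_0(\Omega_b)$. On the quotients it induces an equivariant isomorphism
\[
R=P_bC_w:L_c\to L_b ,
\]
and this construction respects the composition of quasiconformal maps. Our operator is
\[
B=R^*R .
\]
It is a bounded, positive, invertible and equivariant operator on $L_c$. We compute first its Fuglede--Kadison determinant \cite{FK}.

\begin{prop}\label{prop:det}
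$V_R(b)-V_R(c)=3\pi\,\tau_c(\log B)$.
\end{prop}

\begin{proof}
By a change of variables, the operator $A=C_w^*C_w$ on $\D$ satisfies
\[
\langle Au,u\rangle=4\int\frac{|\partial_{\bar z}u-\mu\,\partial_zu|^2}{1-|\mu|^2}\,dx\,dy .
\]
For $u\in L_c$, the number $\langle Bu,u\rangle$ is the minimum of this form on $u+\D_0(\Omega_c)$. So in the block decomposition $\D=L_c\oplus\D_0(\Omega_c)$ we have $B=A_{11}-A_{12}A_{22}^{-1}A_{21}$. It follows that $B$ is a real analytic function of $\mu\in L^\infty$ in operator norm. Expanding the integrand at $\mu=0$ gives
\begin{equation}\label{eq:firstorder}
B=1+T_\mu+O(\|\mu\|_\infty^2).
\end{equation}

Now let $w_t,c_t,R_t,B_t$ correspond to $t\mu$ for $0\leq t\leq1$, so that $c_0=c$ and $c_1=b$. The coefficient of $w_{t+s}\circ w_t^{-1}$ is $s\nu_t+O(s^2)$ in $L^\infty$, where $\nu_t$ represents the velocity of $c_t$. Applying (\ref{eq:firstorder}) at $c_t$ gives
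\[
B_{t+s}=R_t^*\big(1+sT_{\nu_t}+O(s^2)\big)R_t,\qquad\text{hence}\qquad B_t^{-1}\dot B_t=R_t^{-1}T_{\nu_t}R_t .
\]
Differentiate $\log B_t=\int_0^\infty\big((1+r)^{-1}-(B_t+r)^{-1}\big)\,dr$ and use parts (2) and (3) of Lemma \ref{lem:trace}. We get
\[
3\pi\frac{d}{dt}\tau_c(\log B_t)=3\pi\,\tau_c(B_t^{-1}\dot B_t)=3\pi\,\tau_{c_t}(T_{\nu_t})=\frac{d}{dt}V_R(c_t).
\]
Since $B_0=1$, the proposition follows by integration.
\end{proof}

\begin{prop}\label{prop:trace}
$\tau_c(B)=\tau_c(1)\,J(b,c)$. Moreover, $J_k(b,c)=1$ whenever $b_k=c_k$ or $b_k=\sigma_k(c)$.
\end{prop}

\begin{proof}
Let $(u_j)$ be an orthonormal basis of $\D$. Since $P_bC_w$ vanishes on $\D_0(\Omega_c)$, Lemma \ref{lem:trace} gives
\begin{equation}\label{eq:unfold}
\tau_c(B)=\tau_b(RR^*)=\Tr(R^*K_bR)=\sum_j\int_{\F_b}|\nabla P_bC_wu_j|^2 .
\end{equation}
We compute the contribution of $S_k$. Take a component $U$ of $\Omega_c$ that covers it and a Riemann map $f:\DD\to w(U)$. Then $w^{-1}\circ f$ restricts on $\partial\DD$ to the map $h$ of Section \ref{sec:stretch}. Put $Eu=(P_bC_wu)\circ f$, which is a harmonic function on $\DD$ modulo constants. For smooth $u$ it is the Poisson integral
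\begin{equation}\label{eq:poisson}
Eu(z)=\int_{\partial\DD}u(hx)\,p(z,x)\,dm(x),
\end{equation}
where $p$ is the Poisson kernel and $m$ is normalized arc length.

For the rest of the proof, gradients, the Laplacian and the area form $da$ on $\DD$ are hyperbolic. Define
\[
e(z)=\sum_j|\nabla Eu_j(z)|^2 .
\]
This is the squared Hilbert--Schmidt norm of the map $u\mapsto\nabla Eu(z)$, which has rank at most two. So $e$ does not depend on the basis and is $G$-invariant. It is also bounded, because the gradient of a harmonic function at any point is controlled by its Dirichlet energy. The contribution of $S_k$ to (\ref{eq:unfold}) is $\int_{b_k}e\,da$. Since $b_k$ has area $2\pi|\chi(S_k)|$, the first assertion reduces to the following.

\medskip
\textbf{Claim:} The mean value of $4\pi e$ over $b_k$ is $J_k(b,c)$.
\medskip

The idea is to write $4\pi e$ as the Laplacian of a function that grows like the distance in $\mathbb{H}^3$. By Fubini's theorem we can choose $z_0\in\DD$ so that almost every ray from $z_0$ satisfies both the conclusion of Lemma \ref{lem:stretch} and Birkhoff's theorem for $e$. Put $o=F(z_0)$ and use the ball model centered at $o$. There $(\xi|\eta)_o=\log(2/|\xi-\eta|)$ for ideal points $\xi,\eta$. Up to an additive constant, this is $2\pi$ times the Green function of the round sphere. Thus, if $\nu$ is a signed measure of total mass zero and $|\nu|$ has finite logarithmic energy, the functional $u\mapsto\int u\,d\nu$ on smooth functions has squared norm
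\begin{equation}\label{eq:energy}
\frac1{2\pi}\iint(\xi|\eta)_o\,d\nu(\xi)\,d\nu(\eta)
\end{equation}
with respect to the norm of $\D$.

By (\ref{eq:poisson}), each component of $\nabla Eu(z)$ is a functional of this kind, with $\nu$ the corresponding component of $h_*(\nabla p(z,\cdot)\,m)$. The energy is finite because $h^{-1}$ is H\"older. Consider the harmonic measure $\omega_z=p(z,\cdot)\,m$ and the smooth function
\[
\Phi(z)=\iint(hx|hy)_o\,d\omega_z(x)\,d\omega_z(y).
\]
Since $p$ is harmonic in $z$, we have $\Delta\big(p(z,x)p(z,y)\big)=2\langle\nabla p(z,x),\nabla p(z,y)\rangle$. Comparing with (\ref{eq:energy}), we obtain
\begin{equation}\label{eq:laplacian}
\Delta\Phi=4\pi e .
\end{equation}

Next we estimate $\Phi$. The definition of the Gromov product gives the identity
\[
(hx|hy)_o=d(o,Fz)+(hx|hy)_{Fz}-(o|hx)_{Fz}-(o|hy)_{Fz}.
\]
For every $x\in\partial\DD$ we have $\int(x|y)_z\,d\omega_z(y)=\log2$, as one sees by moving $z$ to the origin. Also $(z_0|y)_z\leq(x_0|y)_z$, where $x_0$ is the endpoint of a ray from $z$ through $z_0$. So by (\ref{eq:gromov}), the last three terms of the identity have integrals against $\omega_z\times\omega_z$ that are bounded independently of $z$. Therefore
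\begin{equation}\label{eq:growth}
\Phi(z)=d(Fz_0,Fz)+O(1).
\end{equation}

Let $\bar\Phi(r)$ and $\bar e(r)$ be the averages over the circle of radius $r$ about $z_0$. By (\ref{eq:growth}), the choice of $z_0$ and bounded convergence, $\bar\Phi(r)/r$ tends to $J_k(b,c)$. In the same way, $\frac1r\int_0^r\bar e$ tends to the mean value of $e$. On the other hand, (\ref{eq:laplacian}) gives
\[
\bar\Phi''+\coth(r)\,\bar\Phi'=4\pi\bar e,\qquad\text{so}\qquad\bar\Phi'(r)=\frac{4\pi}{\sinh r}\int_0^r\bar e(s)\sinh s\,ds .
\]
The second formula shows that $\bar\Phi'$ is bounded. Integrating the first from $1$ to $r$ then gives $4\pi\int_1^r\bar e=\bar\Phi(r)+O(1)$. Dividing by $r$ proves the claim.

Finally, suppose that $b_k=c_k$. Then $h$ is the boundary map of a conformal map $\DD\to U$, and by (\ref{eq:poisson}) $Eu$ is the pull-back of $u^U$. If instead $b_k=\sigma_k(c)$, then $h$ is the boundary map of an anticonformal map $\DD\to U^*$, and $Eu$ is the pull-back of $u^{U^*}$. These identities hold for smooth $u$, and so for all $u\in\D$. In both cases $4\pi e\equiv1$ by Lemma \ref{lem:kernel}, and the claim gives $J_k(b,c)=1$.
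\end{proof}

The last assertion of Proposition \ref{prop:trace} is known. It expresses Makarov's theorem that harmonic measure has dimension one \cite{Mak}, and Deroin and Dujardin \cite{DD} proved it in the form that the Lyapunov exponent is constant on a Bers slice.

\section{Global convexity in the length spectrum}\label{sec:convexity}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $M$ be a geometrically finite hyperbolic 3-manifold with incompressible boundary, possibly with rank-1 cusps. For all $b,c\in\T(\partial M)$,
\[
V_R(b)-V_R(c)\ \leq\ \frac{3\pi}{2}\,|\chi(\partial M)|\,\log J(b,c).
\]
Equality holds if and only if either $b=c$, or $M$ is an interval bundle and $b=\sigma(c)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:trace}, the functional $\varphi\mapsto\tau_c(\varphi(B))/\tau_c(1)$ is a probability measure on the spectrum of $B$, which is a compact subset of $(0,\infty)$. Jensen's inequality, Propositions \ref{prop:det} and \ref{prop:trace}, and (\ref{eq:tau}) give
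\[
V_R(b)-V_R(c)=3\pi\,\tau_c(\log B)\leq3\pi\,\tau_c(1)\log\frac{\tau_c(B)}{\tau_c(1)}=\kappa\log J(b,c).
\]

For $b=c$ both sides vanish. For $b=\sigma(c)$ the right side vanishes, so $V_R(\sigma(c))\leq V_R(c)$. When $M$ is an interval bundle $\sigma$ is an involution, so this must be an equality.

Conversely, suppose that equality holds. Then the probability measure is concentrated at one point $\lambda>0$. So $\tau_c((B-\lambda)^2)=0$, and $B=\lambda$ by Lemma \ref{lem:trace}. We will recover $b$ from $B$.

For a component $U$ of $\Omega_c$, let $\Li_{b,U}$ be the image under $h_{b,U}\times h_{b,U}$ of the Liouville measure $|x-y|^{-2}|dx|\,|dy|$ on pairs of distinct points of $\partial\DD$. Douglas' formula for the energy of a Poisson integral \cite{Dou} shows that, for smooth $u$,
\begin{equation}\label{eq:douglas}
\langle BP_cu,P_cu\rangle=\|P_bC_wu\|^2=\frac1{2\pi}\sum_U\iint\big(u(\xi)-u(\eta)\big)^2\,d\Li_{b,U}.
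\end{equation}
Polarizing, for smooth $u,v\geq0$ with disjoint supports we get
\[
\langle BP_cu,P_cv\rangle=-\frac1\pi\sum_U\iint u(\xi)v(\eta)\,d\Li_{b,U}.
\]
Thus $\sum_U\Li_{b,U}$ is locally finite off the diagonal and is determined by $B$. The same formula for the pair $(c,c)$ describes the identity operator. Hence $B=\lambda$ implies
\begin{equation}\label{eq:currents}
\sum_U\Li_{b,U}=\lambda\sum_U\Li_{c,U}.
\end{equation}

A homeomorphism of the circle that conjugates two Fuchsian groups of finite coarea is either M\"obius or singular \cite{Kuu,Aga}. So two of our measures that are carried by the same curve $\partial U$ are mutually singular, unless they come from the same marked hyperbolic structure. For an interval bundle each side of (\ref{eq:currents}) has two terms, all carried by one curve. The two structures on the left must then be the two on the right, which means that $b=c$ or $b=\sigma(c)$.

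Suppose now that $\Omega_c$ has more than two components, and let $U\neq U'$ be two of them. By \cite{SS}, the group $\Gamma_U\cap\Gamma_{U'}$ is finitely generated, and its limit set agrees with $\partial U\cap\partial U'$ up to a countable set. This group has infinite index in $\Gamma_{U'}$. Otherwise the Jordan curves $\partial U$ and $\partial U'$ would coincide, and $U,U'$ would be the only components. The limit set of a finitely generated Fuchsian group of infinite coarea has zero length, so $\Li_{b,U'}$ and $\Li_{c,U'}$ give no mass to $\partial U\times\partial U$. Restricting (\ref{eq:currents}) to this set gives $\Li_{b,U}=\lambda\Li_{c,U}$ for every $U$. Therefore $b=c$.
\end{proof}

No other constant can replace $\kappa$, unless $\T$ is a point. Indeed, take a point $c$ that is not critical and a path $c_t$ through it along which $V_R$ has nonzero derivative. Since $\tau_c(B_t)$ and $\tau_c(\log B_t)$ have the same derivative at $t=0$, the two sides of the inequality agree to first order. With any other constant, the inequality would fail for small $t$ of one sign.

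To state the convexity, regard $\ell_c$ as a function on the set of homotopy classes of closed curves in $\partial M$. Let $\mathcal{K}$ be the convex cone of all finite sums $\sum t_i\ell_{c^i}$ with $t_i>0$ and $c^i\in\T$, ordered pointwise.

\begin{theorem}\label{thm:convex}
Let $M$ be as in Theorem \ref{thm:main}. There is a convex, order-reversing function $\mathcal{V}:\mathcal{K}\to\mathbb{R}$ such that $V_R(c)=\mathcal{V}(\ell_c)$ for all $c\in\T$. Moreover, $e^{-\mathcal{V}/\kappa}$ is concave and homogeneous of degree one. In particular, if $\ell_c\geq\sum t_i\ell_{c^i}$ with $t_i>0$, then
\begin{equation}\label{eq:BM}
e^{-V_R(c)/\kappa}\ \geq\ \sum_it_i\,e^{-V_R(c^i)/\kappa}.
\end{equation}
If $M$ is not an interval bundle, equality in (\ref{eq:BM}) forces $c^i=c$ for all $i$.
\end{theorem}

\begin{proof}
For each $b$ fix an equidistributing sequence on every component. The limits in Lemma \ref{lem:stretch} then define a positive, linear, order-preserving function $J_b$ on $\mathcal{K}$ with $J_b(\ell_c)=J(b,c)$. Put
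\[
\mathcal{V}(\ell)=\sup_{b\in\T}\big(V_R(b)-\kappa\log J_b(\ell)\big).
\]
By Theorem \ref{thm:main}, $\mathcal{V}(\ell_c)=V_R(c)$, and the supremum is attained at $b=c$. Each function in the supremum is convex and order-reversing, so $\mathcal{V}$ is too. It is finite because every element of $\mathcal{K}$ dominates a positive multiple of some $\ell_c$. The function $e^{-\mathcal{V}/\kappa}=\inf_be^{-V_R(b)/\kappa}J_b$ is an infimum of linear functions, so it is concave and homogeneous. Finally, under the hypothesis of (\ref{eq:BM}),
\[
1=J(c,c)\geq\sum_it_i\,J(c,c^i)\geq\sum_it_i\,e^{(V_R(c)-V_R(c^i))/\kappa},
\]
and the equality case follows from that of Theorem \ref{thm:main}.
\end{proof}

The case of a single term says that shorter boundary curves force a larger volume.

\begin{cor}\label{cor:lipschitz}
If $\ell_c(\gamma)\leq L\,\ell_b(\gamma)$ for every closed curve $\gamma$ in $\partial M$, then
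\[
V_R(b)\leq V_R(c)+\frac{3\pi}{2}\,|\chi(\partial M)|\log L .
\]
\end{cor}

This applies whenever there is an $L$-Lipschitz map $M_b\to M_c$ that respects the markings. Observe that the error is additive and depends on $M$ only through $\chi(\partial M)$, however large the two volumes are.

\section{Monotonicity under the skinning map}\label{sec:skinning}

In \cite{VP} the Hessian of $V_R$ at the geodesic class is expressed through the derivative of the skinning map. Theorem \ref{thm:main} relates $V_R$ and $\sigma$ at every point of $\T$.

\begin{theorem}\label{thm:skinning}
Let $M$ be as in Theorem \ref{thm:main} and let $b,c\in\T$. Suppose that for each $k$ one of the following holds:
\begin{enumerate}
\item $b_k=c_k$;
\item $b_k=\sigma_k(c)$;
\item the hyperbolic surface $b_k$ admits a $1$-Lipschitz map to $M_c$ in the homotopy class of $S_k$.
\end{enumerate}
Then $V_R(b)\leq V_R(c)$. The inequality is strict unless $b=c$, or $M$ is an interval bundle and $b=\sigma(c)$. In particular, if $M$ is not an interval bundle and $c$ is not a geodesic class, then
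\[
V_R(\sigma(c))<V_R(c).
\]
\end{theorem}

\begin{proof}
In the first two cases $J_k(b,c)=1$ by Proposition \ref{prop:trace}. In the third, $\ell_c(\gamma)\leq|\gamma|_b$ for all curves in $S_k$, so $J_k(b,c)\leq1$. Hence $J(b,c)\leq1$, and we apply Theorem \ref{thm:main} and its equality case.
\end{proof}

The third case covers all pleated surfaces homotopic to $S_k$, and among them the boundary of the convex core. For example, write $V_R(X,Y)$ for the renormalized volume of the quasi-Fuchsian manifold $Q(X,Y)$. If $X'$ and $Y'$ are the hyperbolic structures of any two pleated surfaces in $Q(X,Y)$ in the homotopy class of the marking, then
\[
V_R(X',Y')\leq V_R(X,Y),
\]
with no additive error.

The two minimality statements left open in \cite[Section 5]{VP} follow at once. They were first proved by other methods (see \cite{BBB19,VP2}).

\begin{cor}\label{cor:minimum}
We have $V_R(X,Y)>0$ for $X\neq Y$. If $M$ is acylindrical, then $V_R$ attains its minimum only at the geodesic class.
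\end{cor}

\begin{proof}
Skinning only the first component of $(X,Y)$ gives $(Y,Y)$. Hence $V_R(X,Y)>V_R(Y,Y)=0$.

If $M$ is acylindrical, then $\sigma$ has a fixed point $c_0$, and $\|d\sigma\|<1$ everywhere in the Teichm\"uller metric \cite{McM90}. The contraction is uniform on each closed ball about $c_0$, so $\sigma^j(c)\to c_0$ for every $c$. For $c\neq c_0$, Theorem \ref{thm:skinning} gives $V_R(c)>V_R(\sigma(c))\geq\lim_jV_R(\sigma^j(c))=V_R(c_0)$.
\end{proof}

\section{Remarks on quasi-Fuchsian manifolds and the Weil--Petersson metric}\label{sec:remarks}

Let $S$ be a connected hyperbolic surface of finite type. For $X,Y\in\T(S)$ put
\[
I(X,Y)=\lim_{j\to\infty}\frac{|\gamma_j|_Y}{|\gamma_j|_X},
\]
where $\gamma_j$ equidistributes on $X$. For closed $S$ this is Bonahon's intersection number of the two Liouville currents \cite{Bon}, normalized so that $I(X,X)=1$. Theorem \ref{thm:main} with $b=(X,Y)$ and $c=(Y,Y)$ bounds $V_R(X,Y)$ in terms of $I$. A symmetry of the Fuchsian case halves this bound and makes it sharp.

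\begin{theorem}\label{thm:intersection}
For all $X,Y\in\T(S)$,
\[
V_R(X,Y)\ \leq\ \frac{3\pi}{2}\,|\chi(S)|\,\log\frac{1+I(X,Y)}{2}.
\]
The two sides differ by $O(d^4)$ as the Teichm\"uller distance $d$ between $X$ and $Y$ tends to zero.
\end{theorem}

\begin{proof}
Take $c=(Y,Y)$ and $b=(X,X)$, with $w$ symmetric about the unit circle. Then $\tau_c(1)=|\chi(S)|$ and $\tau_c(B)=|\chi(S)|\,I(X,Y)$. By (\ref{eq:douglas}), the operator on $L_c$ that corresponds to $(X,Y)$ is $\frac12(1+B)$.

Up to a common factor in the norm, $L_c$ and $L_b$ are both the space $H^{1/2}$ of the circle modulo constants, and $R$ is composition with $w^{-1}$. The Hilbert transform $H$ is an equivariant orthogonal operator on this space. Composition with a quasisymmetric map preserves the symplectic form $\int u\,dv$ \cite{NS}, which means that $R^*HR=H$. It follows that $B^{-1}=H^{-1}BH$. Hence $\tau_c(B^{-1})=\tau_c(B)$ and $\tau_c(\log B)=0$. By Proposition \ref{prop:det} and Jensen's inequality,
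\[
V_R(X,Y)=3\pi\,\tau_c\Big(\log\frac{1+B}2\Big)=\frac{3\pi}2\,\tau_c\Big(\log\frac{2+B+B^{-1}}4\Big)\leq\frac{3\pi}2|\chi(S)|\log\frac{1+I(X,Y)}2 .
\]
If $w$ is extremal then $\|B-1\|=O(d)$, so $\frac14(2+B+B^{-1})=1+O(d^2)$. The loss in Jensen's inequality is therefore $O(d^4)$.
\end{proof}

The Hessian of $V_R$ across the Fuchsian locus is a positive multiple of the Weil--Petersson metric \cite{VP}, so the constant in Theorem \ref{thm:intersection} cannot be lowered. The agreement of the two sides also shows that this computation of the Hessian is equivalent to Wolpert's theorem on the Hessian of $I$ \cite{Wol86}. Since $\log I(X,Y)$ is at most Thurston's distance $\log\sup_\gamma(|\gamma|_Y/|\gamma|_X)$, which is at most $2d$, the theorem refines the bound $V_R(X,Y)\leq3\pi|\chi(S)|\,d$ of \cite{KM}.

Schlenker \cite{Sch19} asked whether $V_R$ is convex for the Weil--Petersson metric. We close by observing that it is not, so the local convexity of \cite{VP,Mor} does not become global in that sense. The reason is that the gradient becomes small near certain noded surfaces, a behavior studied in detail in \cite{BBB23}.

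\begin{prop}\label{prop:WP}
Let $M$ be acylindrical or quasi-Fuchsian, and suppose that $\T$ is not a point. Then there is a Weil--Petersson geodesic in $\T$ along which $V_R$ is not convex.
\end{prop}

\begin{proof}
Let $c_0$ be a geodesic class. Let $c_*$ be a point of the Weil--Petersson completion at which a pants decomposition of $\partial M$ is pinched. In the quasi-Fuchsian case use different decompositions on the two sides. There is a geodesic $c_t$, $0\leq t<T$, that lies in $\T$ and converges to $c_*$ \cite{Wol03}. By (\ref{eq:variation}), the derivative of $V_R(c_t)$ is bounded by a constant times the $L^2$ norm of $\phi_{c_t}$.

This norm tends to zero as $t\to T$. Indeed, $|\phi_{c_t}|\leq\frac32\rho$ by the Kraus--Nehari theorem, so the $\varepsilon$-thin part contributes $O(\varepsilon)$ to the squared norm. On the thick part, any subsequential limit of $\phi_{c_t}$ is a bounded holomorphic quadratic differential on a union of thrice-punctured spheres, and so it is zero.

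Thus the derivative of $V_R(c_t)$ vanishes at $t=0$ and tends to zero as $t\to T$. If $V_R(c_t)$ were convex, it would be constant. By Corollary \ref{cor:minimum} the geodesic would then stay at $c_0$ or in the Fuchsian locus, and it could not converge to $c_*$.
\end{proof}

\end{document}
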